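# Diophantine stability of abelian varieties of positive rank in arbitrary $\mathbf Z_p$-extensions

Claude

*Autonomous unpublished manuscript*

**Abstract:** We show that for every $\mathbf Z_p$-extension $k_\infty/k$ of a number field there is an abelian variety $A$ over $k$ such that $A(k)$ is infinite and $A(k_\infty)=A(k)$. The dimension of $A$ is bounded in terms of $p$ alone. Nothing is assumed about $k$, about $p$, or about the Iwasawa invariants of $k_\infty/k$. The proof reduces the absence of new points in all layers to finitely many local conditions over one number field, which are then met using Kai's theorem on prime values of linear forms.

## 0. Introduction

**(0.1)** Let $L/k$ be an algebraic extension of a number field. Following Mazur and Rubin [MR2], an abelian variety $A$ over $k$ is called *diophantine-stable* for $L/k$ if $A(L)=A(k)$. The case in which $A(k)$ is infinite is of particular interest, since it supplies the hypothesis of the definability theorems of Mazur, Rubin and Shlapentokh [MRS].

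**(0.2)** If $A$ is given and one is free to choose $L$, there is the following general result.

**(0.3) Theorem ([MR2, Thm. 1.2]).** *Let $A$ be a simple abelian variety over $k$, all of whose geometric endomorphisms are defined over $k$. For all $\ell$ in a set of primes of positive density and all $n\ge1$, there are infinitely many cyclic extensions $L/k$ of degree $\ell^n$ with $A(L)=A(k)$.*

**(0.4)** If $L/k$ is given and $A$ is to be found, one must produce a point of infinite order while keeping a Selmer group small. Koymans and Pagano [KP] achieved this for a class of quadratic extensions by combining descent with additive combinatorics. All quadratic extensions were then treated by Alpöge, Bhargava, Ho and Shnidman, and by Zywina, who showed that an elliptic curve suffices.

**(0.5) Theorem ([ABHS], [Z]).** *For every quadratic extension of number fields $L/k$ there is an abelian variety $A$ over $k$ with $\operatorname{rk}A(L)=\operatorname{rk}A(k)>0$.*

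**(0.6)** Now let $L=k_\infty$ be a $\mathbf Z_p$-extension of $k$. The behaviour of Mordell–Weil groups in such towers has been studied since [Mz]. If $k/\mathbf Q$ is abelian and $k_\infty/k$ is cyclotomic, then $E(k_\infty)$ is finitely generated for every elliptic curve $E$ over $\mathbf Q$, by Kato [Ka] and Rohrlich [Ro]. Stability of a positive rank has been obtained from Iwasawa theory in special situations, notably for families of $\mathbf Z_p$-extensions of imaginary quadratic fields [MuR], [Li].

These stability results start from an abelian variety whose Selmer group over the tower is known to be small. For a general $k_\infty/k$ such information is not available, and even the class groups in the tower can have positive $\mu$-invariant. We prove that the existence problem nevertheless always has a positive answer.

**(0.7) Theorem (= Theorem 5.6).** *Let $k$ be a number field, $p$ a prime number and $k_\infty/k$ a $\mathbf Z_p$-extension. There is an abelian variety $A$ over $k$, of dimension at most $2p^5$, such that*
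$$\operatorname{rk}_{\mathbf Z}A(k)>0,\qquad A(k_\infty)=A(k).$$
*In particular, $A(k_\infty)$ is finitely generated and infinite.*

**(0.8)** The variety $A$ is the Weil restriction, from an auxiliary extension $K/k$, of the Jacobian of a curve
$$d\,y^p=\frac{x(1-x)}{1-x/\lambda},\qquad \lambda(1-\lambda)=p^M.$$
Write $K_n$ for the layers of $Kk_\infty/K$. If the rank increases from $K_{n-1}$ to $K_n$, then descent followed by the norm produces a class in $K^\times/K^{\times p}$. A prime at which $d$ is ramified imposes a transverse local condition on this class only if it splits completely in $K_{n-1}$. We therefore use three kinds of primes.

- Primes that split completely in $K_m$ but not in $K_{m+1}$, for one large $m$, exclude growth in all layers $n>m$ at once.
- Primes that stop splitting earlier deal with $n=m,m-1,\dots,2$ in turn, without affecting the higher layers.
- Four inert primes create a point of infinite order over $K$ and exclude growth in $K_1$.

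**(0.9)** Several ingredients are borrowed. Reducing a Selmer group one prime at a time is the method of Mazur and Rubin [MR1], [MR2]. Obtaining a point from prime values of four linear forms is due to Koymans and Pagano [KP], and rests on Kai's theorem [Kai]. Twists of order $p$ and $(1-\zeta_p)$-descent were applied to rank stability in [ABHS]. The curves are of the hypergeometric type studied by Darmon [Da]. The reciprocity argument in 4.4 is modelled on the orthogonality of universal norms under $p$-adic height pairings [MT]. The new points are the arrangement of auxiliary primes by their splitting in the tower, and the uniform treatment of all high layers.

**(0.10)** We do not show that $A$ can be taken to be an elliptic curve over $k$, or geometrically simple. The argument says nothing about a prescribed abelian variety, and it does not cover $\mathbf Z_p^r$-extensions with $r\ge2$.

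**(0.11)** In §1 we fix notation and construct $K$. The descent is carried out in §2. The auxiliary primes are chosen in §3, and the layers $n\ge2$ are treated in §4. In §5 we choose $d$, treat the first layer and prove Theorem 0.7.

## 1. Generalities

**(1.1) Notation.** Fix a $\mathbf Z_p$-extension $k_\infty=\bigcup k_n$ of a number field $k$. It is unramified outside $p$. A finite extension of $k$ is linearly disjoint from $k_\infty$ if and only if it does not contain $k_1$.

For a field $F$ we abbreviate $F^\times/F^{\times p}$ to $F^\times/p$. We write $\equiv$ for equality in this group, and $\langle e\rangle$ for the subgroup generated by $e$. Dimensions of such groups are taken over $\mathbf F_p$.

**(1.2) Proposition.** *There are a finite extension $K/k$ linearly disjoint from $k_\infty$, an element $\lambda\in K$ and an automorphism $c$ of $K/k$ with the following properties, where $K_n:=Kk_n$.*

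*(K1) $\mu_p\subset K$, and $-1$ is a $p$-th power in $K_1$.*

*(K2) All primes above $p$ split completely in $K_2/K$.*

*(K3) $\lambda(1-\lambda)=p^M$ with $M\ge p+6$, both $\lambda$ and $1-\lambda$ are $p$-th powers in $K$, and $c(\lambda)=1-\lambda$.*

*(K4) $[K:k]\le 2p^4$.*

*Proof.* If $p\neq2$, let $k'=k(\mu_p)$. If $p=2$, let $k'=k(\sqrt{-1})$, unless this field is $k_1$, in which case let $k'=k$. Then $k'$ is disjoint from $k_\infty$ and satisfies (K1).

By weak approximation and Krasner's lemma, there is an extension $k''/k'$ of degree $p^2$ which is totally ramified at some prime not above $p$ and satisfies $k''\otimes_{k'} k'_v\simeq k'k_2\otimes_{k'} k'_v$ for all $v\mid p$. It is disjoint from $k'k_\infty$ and satisfies (K2).

Let $M=pj$, let $\theta$ be a root of $X^{2p}-X^p+p^M$, and put $K=k''(\theta)$, $\lambda=\theta^p$ and $\theta'=p^j/\theta$. Then $\theta'^p=1-\lambda$ and $K/k''$ is Galois. The equation $u+u'=1$ has only finitely many solutions in $p$-units of $k''k_1$. Hence $\lambda\notin k''$ for large $j$, which gives $c$.

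It remains to see that $k_1\not\subset K$ for large $j$. If $p\ne2$, then $\operatorname{Gal}(K/k'')$ has order $2$ or is dihedral of order $2p$, so it has no quotient of order $p$. If $p=2$, then $(\theta\pm\theta')^2=1\pm2^{j+1}$. Thus $k_1\subset K$ would force one of the numbers $1\pm2^{j+1}$, $1-2^{2j+2}$ to be a square $s^2$ in $k''k_1$. Then $(1+s)/2$ and $(1-s)/2$ would solve the same unit equation, which is possible for only finitely many $j$. ∎

**(1.3)** We fix such $K,\lambda,c$ for the rest of the article. The field $K$ is totally imaginary, since $1-4p^M<0$. We use the following notation.

- $\gamma$ is a topological generator of $\Gamma=\operatorname{Gal}(K_\infty/K)$, and $t=\gamma-1$. Note that
$$t^{p^r-1}= 1+\gamma+\dots+\gamma^{p^r-1}\quad\text{in }\mathbf F_p[\gamma].\tag{1.3.1}$$
- $a\in K^\times$ satisfies $K_1=K(a^{1/p})$. By (K2), $a$ is a $p$-th power at all primes above $p$. By (K1), either $-1\equiv1$ in $K^\times/p$, or $p=2$ and $a\equiv-1$. We call the latter case *exceptional*.
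- $\Sigma_1$ (resp. $\Sigma_2$) is the set of primes of $K$ dividing $1-\lambda$ (resp. $\lambda$). These two sets partition the primes above $p$. They are interchanged by $c$, which we extend to $K_\infty$ by letting it act trivially on $k_\infty$.
- The *level* of a prime $v\nmid p$ of $K$ is the largest $m\le\infty$ such that $v$ splits completely in $K_m$. If $m<\infty$, the $p^m$ primes of $K_m$ above $v$ are inert in $K_\infty$.

**(1.4) Hilbert symbols.** For a finite place $w$ of a finite extension $F/K$, let $H_w=F_w^\times/p$. Identifying $\mu_p$ with $\mathbf F_p$, we write the Hilbert symbol additively as a perfect pairing $(\ ,\ )_w:H_w\times H_w\to\mathbf F_p$. The reciprocity law states that $\sum_w(s,u)_w=0$ for $s,u\in F^\times$.

If $w\nmid p$, then $\dim H_w=2$. A class is *unramified* if its valuation is divisible by $p$, and *ramified* otherwise. For unramified $u$ we have
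$$(s,u)_w=\operatorname{ord}_w(s)\,[u]_w,$$
where $[u]_w\in\mathbf F_p$ is the power residue symbol, with a suitable sign convention. The annihilator of a ramified line $\langle e\rangle$ is $\langle-e\rangle$. If $F/K$ is unramified at $v\nmid p$ and $u\in F^\times$ is unramified above $v$, then
$$[N_{F/K}u]_v=\sum_{w\mid v}[u]_w.\tag{1.4.1}$$

**(1.5) Selmer groups.** Let $W=(W_v)$ be a family of subgroups $W_v\subset H_v$, indexed by the finite places of $K$. Assume that $W_v$ is a line for all $v\nmid p$, and is the unramified line for almost all $v$. The group $S(W)$ of all $s\in K^\times/p$ with $s_v\in W_v$ for every $v$ is finite. The Greenberg–Wiles formula [NSW, Thm. 8.7.9] reads
$$\dim S(W)-\dim S(W^\perp)=\sum_{v\mid p}\left(\dim W_v-\tfrac12\dim H_v\right).\tag{1.5.1}$$

We shall need the following case of the Green–Tao–Ziegler theorem for number fields.

**(1.6) Theorem (Kai [Kai, §13]).** *Let $T$ be a finite set of finite primes of $K$ such that the ring $O_T$ of $T$-integers is principal. Let $b_1,\dots,b_4\in O_T$ be distinct, and let $\Omega_v\subset K_v^2$ $(v\in T)$ be non-empty open sets. Then there is $(X,Y)\in O_T^2$, lying in every $\Omega_v$, such that the elements $X-b_iY$ generate four distinct prime ideals of $O_T$.*

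## 2. Descent

**(2.1) The curves.** Put
$$f(x)=\frac{x(1-x)}{1-x/\lambda}.$$
For a field $F\supset K$ and $e\in F^\times$, let $C_e$ be the smooth projective curve $e\,y^p=f(x)$ over $F$, and let $J_e$ be its Jacobian. The function $x$ is totally ramified at four rational points $P_0,P_1,P_\lambda,P_\infty$, and $C_e$ has genus $p-1$.

Fix a generator $\zeta$ of $\mu_p$. The automorphism $y\mapsto\zeta y$ makes $\mathcal O=\mathbf Z[\zeta]$ act on $J_e$. Let $\pi=1-\zeta$. The group $J_e[\pi]$ has the basis $P_0-P_\infty$, $P_1-P_\infty$, and $p$ times these divisors are the divisors of $x$ and $1-x$.

By [Sch] (see also [PS]) there is an injective homomorphism, compatible with extension of $F$,
$$\delta=(\delta_1,\delta_2):J_e(F)/\pi J_e(F)\hookrightarrow(F^\times/p)^2.$$
It is computed by representing a class by an $F$-rational divisor disjoint from the four ramification points, and evaluating $x$ and $1-x$ on that divisor. At a ramification point one first multiplies these functions by $p$-th powers of functions, using the equation of $C_e$. In view of (K3), this gives
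$$\delta(P_0-P_\lambda)=(e,1),\qquad\delta(P_1-P_\lambda)=(1,-e).\tag{2.1.1}$$
If $F$ is a number field, then
$$\dim J_e(F)/\pi J_e(F)=2+\operatorname{rk}_{\mathcal O}J_e(F).\tag{2.1.2}$$

**(2.2) Proposition.** *Let $w$ be a finite place of a finite extension $F/K$, let $e\in F_w^\times$, and let $(s_1,s_2)\in\delta(J_e(F_w))$.*

*(1) If $w\nmid p$ and $e$ is unramified, then $s_1$ and $s_2$ are unramified.*

*(2) If $w\nmid p$ and $e$ is ramified, then $s_1\in\langle e\rangle$ and $s_2\in\langle-e\rangle$.*

*(3) If $w\mid p$, then $(s_1,e)_w=(s_2,e)_w=0$.*

*(4) If $w$ lies above $\Sigma_j$, then $s_j\in\langle e\rangle$.*

*Proof.* It suffices to consider $(s_1,s_2)=(N x,N(1-x))$, where $N$ is the norm from a finite extension $F'/F_w$ and $x\in F'\smallsetminus\{0,1,\lambda\}$ satisfies $f(x)\equiv e$.

(1) The elements $\lambda$ and $1-\lambda$ are units at $w$. So either at most one of $x$, $1-x$, $1-x/\lambda$ has non-zero valuation, or all three have the same negative valuation. In both cases all three are unramified in $F'$, because $f(x)$ is.

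(2) Suppose that $p$ divides the ramification index of $F'/F_w$. Then $x$ and $1-x$ are unramified in $F'$, by (1), and the norm of a unit of $F'$ is a $p$-th power. Otherwise $f(x)$ is ramified in $F'$, so $x$ reduces to $0,1,\lambda$ or $\infty$. By (K3) we then have, respectively,
$$(x,1-x)\equiv(e,1),\quad(1,-e),\quad(1,1),\quad(e,-e).\tag{2.2.1}$$

(3) The elements $-1$, $\lambda$ and $1-\lambda$ are $p$-th powers in $F'$. Hence $(z,z)=0$ for all $z\in F'^\times$. The Steinberg relation $(z,1-z)=0$, applied to $z=x$, $x/\lambda$ and $(1-x)/(1-\lambda)$, shows that $x$, $1-x$ and $1-x/\lambda$ are mutually orthogonal. Thus $x$ and $1-x$ are orthogonal to $f(x)\equiv e$ over $F'$. Now apply the projection formula.

(4) Every element of $1+p^3O_{F'}$ is a $p$-th power, and
$$f(x)=\frac{\lambda x}{1-(1-\lambda)/(1-x)}=\frac{-\lambda(1-x)}{1-\lambda/x}.\tag{2.2.2}$$
Let $j=1$. Since $M\ge6$, one of $1-x$ and $(1-\lambda)/(1-x)$ lies in $p^3O_{F'}$. In the first case $x\equiv1$, and in the second $x\equiv f(x)\equiv e$. If $j=2$, then one of $x$ and $\lambda/x$ lies in $p^3O_{F'}$, so $1-x\equiv1$ or $1-x\equiv e$. ∎

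**(2.3) Twists attached to a layer.** For $n\ge1$ write $F=K_{n-1}$ and $K_n=F(\beta)$ with $\beta^p=\alpha\in F$. If $n=1$, take $\alpha=a$. The class of $\alpha$ in $F^\times/p$ is unramified outside $p$. It is fixed by $\Gamma$, since $K_n/K$ is abelian and $\mu_p\subset K$. Given $d\in K^\times$, we call
$$e=d\alpha^i\qquad(1\le i\le p-1)$$
the *twists of $d$ in the layer $n$*.

**(2.4) Proposition.** *(1) If $J_e(F)$ is finite for all twists $e$ of $d$ in the layer $n$, then $\operatorname{rk}J_d(K_n)=\operatorname{rk}J_d(K_{n-1})$.*

*(2) Let $n\ge2$ and let $e$ be such a twist. If $N_{F/K}\,\delta_j(J_e(F))\subset\langle a\rangle$ for $j=1,2$, then $J_e(F)$ is finite.*

*Proof.* Let $N=p^{n-1}$ and $\sigma=\gamma^N$, and put $\zeta_1=\sigma(\beta)/\beta$. The isomorphism $C_e\to C_d$ given by $(x,y)\mapsto(x,\beta^iy)$ identifies $J_e(F)$ with
$$B=\{P\in J_d(K_n)\mid\sigma P=\zeta_1^iP\}.$$
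Statement (1) follows, because $\sigma$ is diagonalisable on the $\mathbf Q(\zeta)$-vector space $J_d(K_n)\otimes\mathbf Q$.

The group $B$ is stable under $\gamma$. The above isomorphism does not change $x$, so $\delta(\gamma P)=\gamma\,\delta(P)$ for $P\in B$. Moreover, $B$ is a finitely generated module over
$$\mathcal O[\gamma]/(\gamma^N-\zeta_1^i)\simeq\mathbf Z[\mu_{p^n}],$$
and in this ring $\pi$ is a unit multiple of $t^N$.

If $B$ is infinite, there is therefore $P\in B$ with $t^{N-1}P\notin\pi B$. By (1.3.1) and the injectivity of $\delta$, one of the classes $N_{F/K}\delta_j(P)$ is not a $p$-th power in $F$. But $a$ is a $p$-th power in $F$ when $n\geq 2$. This proves (2). ∎

## 3. Auxiliary primes

**(3.1) Selmer groups attached to a layer.** For $v\mid p$, let $L_v(n)\subset H_v$ be the group of classes that become $p$-th powers in a completion of $K_n$ above $v$. It is zero if $v$ splits completely in $K_n$. Otherwise it is a line which does not depend on $n$.

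Let $Q$ be a finite set of primes of level at least $1$, and let $\ell=(\ell_v)_{v\in Q}$ be a family of ramified lines $\ell_v\subset H_v$. For $j=1,2$, define $S_j(n,Q,\ell)\subset K^\times/p$ by the local conditions
$$W_v=\begin{cases}L_v(n),&v\in\Sigma_j,\\ L_v(n)^\perp,&v\in\Sigma_{3-j},\\ \ell_v,&v\in Q,\\ \text{the unramified line},&\text{otherwise}.\end{cases}$$
Both groups contain $a$. By (K1) we have $\ell_v^\perp=\ell_v$, so the conditions for $j=1$ and $j=2$ are annihilators of each other. As $c$ interchanges $\Sigma_1$ and $\Sigma_2$, formula (1.5.1) gives
$$\dim S_1(n,Q,\ell)=\dim S_2(n,Q,\ell).\tag{3.1.1}$$

**(3.2) Proposition.** *(1) Let $v\notin Q$ be a prime of level at least $1$ at which both groups $S_j(n,Q,\ell)$ have non-zero localisation. If $v$ is added to $Q$, with any ramified line, then each $S_j(n,Q,\ell)$ is replaced by the kernel of its localisation at $v$.*

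*(2) Let $Z\subset K^\times/p$ be a finite subgroup containing $a$, let $s,s'\in K^\times/p$ lie outside $Z$, and let $1\le m<\infty$. There are infinitely many primes of level $m$ at which $Z$ is trivial and both $s$ and $s'$ are non-trivial.*

*Proof.* (1) Let $s$ lie in the new group $S_j$. Choose $u$ in the old group $S_{3-j}$ with $[u]_v\ne0$. Reciprocity gives $(s,u)_v=0$. So $s_v$ is unramified and lies in a ramified line, hence is trivial. The opposite inclusion is clear.

(2) There is a linear form on $\langle Z,s,s'\rangle$ which vanishes on $Z$ but at neither $s$ nor $s'$; this holds also for $p=2$. It defines an automorphism of the corresponding Kummer extension $E/K$ which is trivial on $E\cap K_{m+1}=K_1$. Extend this automorphism to $EK_{m+1}$ so that it acts as $\gamma^{p^m}$ on $K_{m+1}$, and apply the Čebotarev density theorem. ∎

**(3.3) Universal norms.** Let $X_j(K_r)$ be the group of classes in $K_r^\times/p$ that are unramified outside $p$ and, at each prime above $\Sigma_j$, become local $p$-th powers in some layer of $K_\infty$. These groups are finite, and the norm maps $X_j(K_{r+1})$ into $X_j(K_r)$. Put
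$$U_j=\langle a\rangle\cdot\bigcap_{r\ge0}N_{K_r/K}X_j(K_r).$$
Then $U_2=c(U_1)$. Write $\dim U_1=\dim U_2=\rho+1$.

Fix $m\ge2$ so large that the following two conditions hold.

(M1) $N_{K_m/K}X_j(K_m)$ equals the above intersection, for $j=1,2$.

(M2) Each $v\mid p$ either splits completely in $K_\infty$ or has at most $p^{m-1}$ primes of $K_\infty$ above it.

By (M2), $L_v(r)=L_v(m+1)$ for all $r\ge m+1$. A local norm from $K_{m+1}$ is orthogonal to $L_v(m+1)$. Therefore
$$U_j\subset S_j(m+1,\emptyset,\emptyset).\tag{3.3.1}$$

**(3.4) Proposition.** *There are finite sets $Q_r$ of primes of level $r$ $(1\le r\le m)$, and ramified lines $\ell_v$ for $v\in Q:=\bigcup_rQ_r$, with the following properties.*

*(1) Let $2\le n\le m+1$ and $Q_{\ge n-1}=\bigcup_{r\ge n-1}Q_r$. Let $\ell'$ be any family of ramified lines on $Q_{\ge n-1}$ which agrees with $\ell$ outside $Q_{n-1}$. Then*
$$S_1(n,Q_{\ge n-1},\ell')=S_2(n,Q_{\ge n-1},\ell')=\langle a\rangle.$$

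*(2) There are $v_1,\dots,v_\rho\in Q_m$ such that $u\mapsto([u]_{v_1},\dots,[u]_{v_\rho})$ is an isomorphism $U_j/\langle a\rangle\to\mathbf F_p^\rho$ for $j=1,2$, and such that $U_1$ is trivial at all other primes of $Q_m$.*

*Proof.* We begin with $n=m+1$. Using 3.2(2) with $Z=\langle a\rangle$, choose primes $v_1,\dots,v_\rho$ of level $m$ one after another so that, for both $j$, some element of $U_j$ is trivial at $v_1,\dots,v_{i-1}$ but not at $v_i$. This gives the isomorphisms in (2). By (3.3.1), statement 3.2(1) applies at every step. The resulting groups $S_1,S_2$ thus consist of classes that are trivial at $v_1,\dots,v_\rho$.

Suppose that they are larger than $\langle a\rangle$. By (3.1.1) we can pick $s\in S_1$ and $s'\in S_2$ outside $\langle a\rangle$. Neither lies in $U_1$, since both are trivial at all $v_i$. Apply 3.2(2) with $Z=U_1$ and add the resulting prime of level $m$. Both dimensions drop by one. After finitely many steps we obtain $Q_m$. By 3.2(1), statement (1) holds for $n=m+1$ and every choice of lines. Fix the lines $\ell_v$ $(v\in Q_m)$ arbitrarily.

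Now let $2\le n\le m$, and suppose that $Q_{\ge n}$ and its lines have been fixed. By 3.2 and (3.1.1), finitely many primes of level $n-1$ cut both groups $S_j(n,Q_{\ge n},\ell)$ down to $\langle a\rangle$, whatever lines are used at the new primes. Let $Q_{n-1}$ be the set of these primes, fix lines at them arbitrarily, and continue downwards. ∎

## 4. The layers $n\ge2$

**(4.1)** Fix $Q$ and $\ell$ as in Proposition 3.4. In this section $d\in K^\times$ is assumed to satisfy the following conditions.

(D1) $d$ is a $p$-th power at all primes above $p$.

(D2) $d$ generates $\ell_v$ for every $v\in Q$.

(D3) The set $R$ of the remaining primes at which $d$ is ramified consists of primes of level $0$.

Let $n\ge2$ and $F=K_{n-1}$, and let $e=d\alpha^i$ be a twist of $d$ in the layer $n$. Fix $j\in\{1,2\}$ and $s\in\delta_j(J_e(F))$, and put $\bar s=N_{F/K}s$. Our aim is to show that $\bar s\in\langle a\rangle$.

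As $-1$ is a $p$-th power in $F$, Proposition 2.2 gives the following information.

(a) $s$ is unramified outside $p$, $Q$ and $R$.

(b) $s_w\in\langle e\rangle$ at every $w$ above $Q$.

(c) $s$ is a local norm from $K_n$ at every $w\mid p$.

(d) At every $w$ above $\Sigma_j$, the class $s$ becomes a local $p$-th power in $K_n$.

For (c) and (d) we have used that $e\equiv\alpha^i$ above $p$, by (D1).

**(4.2) Proposition.** *If $2\le n\le m+1$, then $\bar s\in\langle a\rangle$.*

*Proof.* By (c), $\bar s_v\in L_v(n)^\perp$ for all $v\mid p$. By (d), $\bar s_v\in L_v(n)$ for $v\in\Sigma_j$. At a prime of level at most $n-2$ the residue degree in $F/K$ is divisible by $p$, so $\bar s$ is unramified there. Together with (a), this shows that $\bar s$ is unramified outside $p$ and $Q_{\ge n-1}$.

A prime $v\in Q_{\ge n-1}$ splits completely in $F$. Since the class of $\alpha$ is $\Gamma$-invariant, it defines the same unramified class $\varepsilon_v\in H_v$ at all $w\mid v$. This class is trivial if $v$ has level at least $n$. By (b), $\bar s_v$ lies in $\ell'_v:=\langle d\varepsilon_v^i\rangle$. Hence $\bar s\in S_j(n,Q_{\ge n-1},\ell')$, and 3.4(1) applies. ∎

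**(4.3)** If $n\ge m+2$, no prime of $Q$ splits completely in $F$, so the preceding argument gives only that $\bar s$ is unramified outside $p$. Instead we use the ramification of $s$ itself at $Q_m$, by pairing $s$ with classes whose norms are universal.

**(4.4) Proposition.** *If $n\ge m+2$, then $\bar s\in\langle a\rangle$.*

*Proof.* The primes of $K_m$ above $Q\cup R$ are inert in $F$, and $F\neq K_m$. By (a) and (d), $N_{F/K_m}s\in X_j(K_m)$. Hence $\bar s\in U_j$, by (M1).

Let $\tilde u\in X_{3-j}(F)$, and put $u=N_{F/K}\tilde u$ and $u'=t^{p^m-1}\tilde u$. By (M1), $u\in U_{3-j}$, and every class in $U_{3-j}/\langle a\rangle$ arises in this way. We evaluate the reciprocity law $\sum_w(s,u')_w=0$, grouping the places $w$ according to the prime $v$ of $K$ below them. We use the fact that $t$ is nilpotent on any $\mathbf F_p[\operatorname{Gal}(F/K)]$-module, so that $t^{p^m-1}$ kills every such module of dimension at most $p^{m-1}$.

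*Primes $v\nmid p$ outside $Q\cup R$.* Both classes are unramified, so the contribution is zero.

*Primes $v\in Q\cup R$ of level less than $m$.* The unramified classes in $\bigoplus_{w\mid v}H_w$ form a module of dimension at most $p^{m-1}$. So $u'$ is trivial above $v$.

*Primes $v\mid p$.* Let $D_v\subset\bigoplus_{w\mid v}H_w$ be the module of classes that become $p$-th powers in some layer of $K_\infty$. By (M2), $\dim D_v\le p^{m-1}$. If $v\in\Sigma_{3-j}$, then $\tilde u$ localises into $D_v$, so $u'$ is trivial above $v$. If $v\in\Sigma_j$, then $s$ localises into $D_v$, and
$$\sum_{w\mid v}(s,u')_w=\sum_{w\mid v}\left((\gamma^{-1}-1)^{p^m-1}s,\ \tilde u\right)_w=0.$$

*Primes $v\in Q_m$.* The element $\gamma$ permutes the $p^m$ places $w\mid v$ cyclically. By (1.3.1) and (1.4.1), $[u']_w=[u]_v$ for each of them. By (b) we can write $s_w\equiv e^{b_w}$. The contribution of $v$ is therefore
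$$\operatorname{ord}_v(d)\Big(\sum_{w\mid v}b_w\Big)[u]_v.$$
On the other hand, $p$ divides $[F_w:K_v]$, so the local norm of $d$ is a $p$-th power. It follows that
$$[\bar s]_v=i\,\kappa_v\sum_{w\mid v}b_w,\qquad \kappa_v:=[\alpha]_w.$$
Here $\kappa_v$ does not depend on $w$, and it is non-zero because $w$ is inert in $K_n$. So the contribution of $v$ is $c_v[\bar s]_v[u]_v$, where $c_v=\operatorname{ord}_v(d)/(i\kappa_v)\ne0$.

One of $\bar s$ and $u$ lies in $U_1$. By 3.4(2), only $v_1,\dots,v_\rho$ contribute, and we obtain
$$\sum_{r=1}^{\rho}c_{v_r}[\bar s]_{v_r}[u]_{v_r}=0.$$
Again by 3.4(2), the vector $([u]_{v_r})_r\in\mathbf F_p^\rho$ is arbitrary. Hence all $[\bar s]_{v_r}$ vanish. Since $\bar s\in U_j$, this means that $\bar s\in\langle a\rangle$. ∎

**(4.5) Corollary.** *If $d$ satisfies (D1)–(D3), then $\operatorname{rk}J_d(K_n)=\operatorname{rk}J_d(K_1)$ for all $n\ge1$.*

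*Proof.* This follows from Propositions 2.4, 4.2 and 4.4. ∎

## 5. The first layer and the main result

**(5.1) Local data above $p$.** By (K2), $L_v(2)=0$ for all $v\mid p$. Let $G$ be the group of classes in $K^\times/p$ that lie in $\ell_v$ at each $v\in Q$ and are unramified outside $p$ and $Q$. The case $n=2$ of 3.4(1) says that
$$\{s\in G\mid s\text{ is trivial at }\Sigma_j\}=\langle a\rangle\qquad(j=1,2).\tag{5.1.1}$$

We now fix $g\in G$ and classes $\xi_v\in H_v$ for $v\in\Sigma_2$. In the non-exceptional case we take $g=1$ and $\xi_v=1$.

In the exceptional case, (1.5.1) shows that $\dim G>1$, since the dual group contains $a$. Take any $g\in G\smallsetminus\langle a\rangle$. By (5.1.1) it is non-trivial at some prime of $\Sigma_2$, so we can choose the $\xi_v$ with
$$\sum_{v\in\Sigma_2}(g,\xi_v)_v=1.\tag{5.1.2}$$

**(5.2) Proposition.** *There are $x\in K\smallsetminus\{0,1,\lambda\}$ and a set $R=\{q_0,q_1,q_\lambda,q_\infty\}$ of four primes outside $p$ and $Q$ such that, with $d=f(x)$, the following statements hold.*

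*(1) At $v\in\Sigma_1$ we have $(x,1-x,d)\equiv(1,g,1)$. At $v\in\Sigma_2$ we have $(x,1-x,d)\equiv(\xi_v,1,1)$.*

*(2) At $v\in Q$ we have $x\equiv1-x\equiv1$, and $d$ generates $\ell_v$.*

*(3) For $b=0,1,\lambda$, the element $x-b$ has valuation $1$ at $q_b$ and $-1$ at $q_\infty$. It is unramified at all other primes outside $p$ and $Q$.*

*(4) The four symbols $[a]_q$ $(q\in R)$ are equal and non-zero.*

*(5) Each $q\in R$ is unramified over $\mathbf Q$ and has residue characteristic greater than $p+1$.*

*In particular, $d$ satisfies (D1)–(D3).*

*Proof.* Fix $z\in K\smallsetminus\{0,1,\lambda\}$ and a prime $v_0$ of level $0$. Let $T$ be a finite set of primes containing $Q$, $v_0$, the primes above $p$ and all primes excluded by (5). Enlarge it so that $O_T$ is principal and $z$, $z-1$, $z-\lambda$ are units of $O_T$. We look for $x$ in the form $x=z+Y/X$, so that
$$x-b=(z-b)\,\frac{X+Y/(z-b)}{X}\qquad(b=0,1,\lambda).$$
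At each $v\in T$ we may impose non-empty open conditions on $x$ and on $X\neq0$ independently. We impose the following.

- At $v\in\Sigma_2$: $x\equiv\xi_v$, and both $x$ and $\lambda/x$ are divisible by $p^3$. This is possible because $M\ge p+6$.
- At $v\in\Sigma_1$: $1-x\equiv g$, and both $1-x$ and $(1-\lambda)/(1-x)$ are divisible by $p^3$.
- At $v\in T$ not above $p$: $x$ is so close to $\lambda$ that $x$ and $1-x$ are $p$-th powers. The class of $1-x/\lambda$ generates $\ell_v$ if $v\in Q$, and is trivial otherwise.
- $X$ is a uniformiser at $v_0$ and a $p$-th power at all other $v\in T$.

Apply Theorem 1.6 to the four forms $X+Y/(z-b)$ and $X$. Let $q_b$ and $q_\infty$ be the primes that their values generate. Statement (1) follows from (2.2.2), and (2), (3) and (5) hold by construction.

Recall that $a$ is trivial at $p$ and at $Q$, and unramified elsewhere. Reciprocity for the pair $X,a$ gives $[a]_{q_\infty}=-[a]_{v_0}\ne0$. Reciprocity for the pair $x-b,a$ gives $[a]_{q_b}=[a]_{q_\infty}$. This proves (4), which implies that the primes of $R$ have level $0$. ∎

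From now on $x$ and $d$ are as in Proposition 5.2. As in (2.2.1),
$$(x,1-x)\equiv(d,1)\ \text{ at }q_0,\qquad(1,-d)\ \text{ at }q_1,\qquad(1,1)\ \text{ at }q_\lambda.\tag{5.2.1}$$

**(5.3) Proposition.** *The group $J_d(K)$ is infinite.*

*Proof.* The point $P=(x,1)\in C_d(K)$ satisfies $\delta(P-P_\lambda)=(x,1-x)$. This class is non-trivial and is unramified at $q_\lambda$. Every non-trivial element of $\langle d\rangle\times\langle-d\rangle$ is ramified at $q_\lambda$. By (2.1.1), the image of $\delta$ therefore has dimension at least $3$. Now use (2.1.2). ∎

**(5.4) Proposition.** *For every twist $e=da^i$ of $d$ in the layer $1$, the group $J_e(K)$ is finite.*

*Proof.* Put $e_1=e$ and $e_2=-e$. Let $V_j$ be the group of classes in $K^\times/p$ that are trivial at $\Sigma_j$, lie in $\langle e_j\rangle$ at each prime of $Q\cup R$, and are unramified outside $p$, $Q$ and $R$. By Proposition 2.2, $\delta(J_e(K))\subset V_1\times V_2$.

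The local conditions defining $V_1$ and $V_2$ are annihilators of each other, so $\dim V_1=\dim V_2$ by (1.5.1). In view of (2.1.2), it suffices to show that $V_1=\langle e\rangle$.

Let $s\in V_1$. Reciprocity with $a$, together with 5.2(4), shows that the four valuations of $s$ at $R$ have sum zero in $\mathbf F_p$. The classes $e$, $x$ and $(1-x)/g$ satisfy all the conditions defining $V_1$ away from $R$. Their valuations at $(q_0,q_1,q_\lambda,q_\infty)$ are
$$(1,1,-1,-1),\qquad(1,0,0,-1),\qquad(0,1,0,-1),$$
and these vectors span the space of vectors with sum zero. By (5.1.1), after multiplying $s$ by a power of $e\in V_1$, we may therefore assume that
$$s=a^{r_0}\,x^{r_1}\left((1-x)/g\right)^{r_2}\qquad(r_0,r_1,r_2\in\mathbf F_p).$$
We examine the conditions at $R$ by means of (5.2.1).

*The non-exceptional case.* Here $g=1$ and $-1\equiv1$. At $q_\lambda$, $q_0$ and $q_1$, in this order, the conditions read
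$$a^{r_0}\in\langle da^i\rangle,\qquad d^{r_1}\in\langle da^i\rangle,\qquad d^{r_2}\in\langle da^i\rangle.$$
At each of these primes $a$ and $d$ form a basis of $H_q$, and $i\ne0$. Hence $r_0=r_1=r_2=0$.

*The exceptional case.* Here $p=2$, $a\equiv-1$ and $e\equiv-d$. The conditions at $q_\lambda$ and $q_1$ read
$$r_0+r_2[g]_{q_\lambda}=0,\qquad r_0+r_2[g]_{q_1}=0.$$
Apply reciprocity to $g$ and $d/x=(1-x)/(1-x/\lambda)$. The class $d/x$ is trivial at $\Sigma_1$, equals $\xi_v$ at $v\in\Sigma_2$, and lies in $\ell_v$ at $v\in Q$. Elsewhere it is ramified only at $q_1$ and $q_\lambda$. So (5.1.2) gives $[g]_{q_1}+[g]_{q_\lambda}=1$, whence $r_2=r_0=0$. Finally, the condition $d^{r_1}\in\langle-d\rangle$ at $q_0$ gives $r_1=0$. ∎

**(5.5) Theorem.** *The group $J_d(K)$ is infinite, and $J_d(K_\infty)=J_d(K)$.*

*Proof.* The first assertion is Proposition 5.3. By 2.4(1), 4.5 and 5.4, all the groups $J_d(K_n)$ have the same rank.

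We next show that $J_d(K_\infty)_{\rm tors}=J_d[\pi]$. Let $E$ be the maximal unramified extension of $K_{q_0}$. It contains $K_\infty$. Let $E'=E(d^{1/p})$, and let $\tau$ generate $\operatorname{Gal}(E'/E)$, which has order $p$. The curve $C_1$ has good reduction at $q_0$, since $q_0\nmid p$ and its four branch points remain distinct modulo $q_0$.

Under the isomorphism $C_d\simeq C_1$ over $E'$, a torsion point of $J_d(E)$ becomes a torsion point $P'\in J_1(E')$ with $\tau P'=\zeta'P'$, where $\zeta'$ is a generator of $\mu_p$. As $\tau$ acts trivially on the residue field, $(1-\zeta')P'$ reduces to zero. The absolute ramification index of $E'$ is $p$, which is less than the residue characteristic minus one, by 5.2(5). Reduction is therefore injective on torsion [Kz, Appendix]. Hence $\pi P'=0$, as claimed.

Now let $P\in J_d(K_\infty)$. Since the rank does not grow, $\gamma P-P$ is a torsion point, so it is killed by $\pi$. Thus $\pi P\in J_d(K)$. The class $\delta(\pi P)$ becomes trivial over $K_\infty$, so it lies in $\langle a\rangle\times\langle a\rangle$. At $q_0$ it lies in $\langle d\rangle\times\langle-d\rangle$, by 2.2(2). As $a$ is unramified and non-trivial at $q_0$, the class $\delta(\pi P)$ is trivial. Hence $P\in J_d(K)+J_d[\pi]=J_d(K)$. ∎

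**(5.6) Theorem.** *For every $\mathbf Z_p$-extension $k_\infty/k$ of a number field there is an abelian variety $A$ over $k$, of dimension at most $2p^5$, such that $A(k)$ is infinite and $A(k_\infty)=A(k)$.*

*Proof.* Let $A=\operatorname{Res}_{K/k}J_d$. Its dimension is $(p-1)[K:k]\le2p^5$. Since $K$ is linearly disjoint from $k_\infty$, we have $A(k_n)=J_d(K\otimes_kk_n)=J_d(K_n)$ for all $n\ge0$. The result follows from Theorem 5.5. ∎

## References

[ABHS] L. Alpöge, M. Bhargava, W. Ho, A. Shnidman, *Rank stability in quadratic extensions and Hilbert's tenth problem for the ring of integers of a number field*, arXiv:2501.18774.

[Da] H. Darmon, *Rigid local systems, Hilbert modular forms, and Fermat's last theorem*, Duke Math. J. **102** (2000), 413–449.

[Kai] W. Kai, *Linear patterns of prime elements in number fields*, arXiv:2306.16983.

[Ka] K. Kato, *$p$-adic Hodge theory and values of zeta functions of modular forms*, Astérisque **295** (2004), 117–290.

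[Kz] N. M. Katz, *Galois properties of torsion points on abelian varieties*, Invent. Math. **62** (1981), 481–502.

[KP] P. Koymans, C. Pagano, *Hilbert's tenth problem via additive combinatorics*, arXiv:2412.01768.

[Li] M. F. Lim, *On Iwasawa theory of abelian varieties over $\mathbf Z_p^2$-extension with applications to Diophantine stability and integrally Diophantine extensions*, arXiv:2604.05739.

[Mz] B. Mazur, *Rational points of abelian varieties with values in towers of number fields*, Invent. Math. **18** (1972), 183–266.

[MR1] B. Mazur, K. Rubin, *Ranks of twists of elliptic curves and Hilbert's tenth problem*, Invent. Math. **181** (2010), 541–575.

[MR2] B. Mazur, K. Rubin, *Diophantine stability* (with an appendix by M. Larsen), Amer. J. Math. **140** (2018), 571–616.

[MRS] B. Mazur, K. Rubin, A. Shlapentokh, *Existential definability and diophantine stability*, J. Number Theory **254** (2024), 1–64.

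[MT] B. Mazur, J. Tate, *Canonical height pairings via biextensions*, in: Arithmetic and Geometry I, Progress in Math. **35**, Birkhäuser, Boston, 1983, pp. 195–237.

[MuR] K. Müller, A. Ray, *Hilbert's tenth problem for families of $\mathbf Z_p$-extensions of imaginary quadratic fields*, preprint, 2024.

[NSW] J. Neukirch, A. Schmidt, K. Wingberg, *Cohomology of Number Fields*, 2nd ed., Grundlehren **323**, Springer, Berlin, 2008.

[PS] B. Poonen, E. F. Schaefer, *Explicit descent for Jacobians of cyclic covers of the projective line*, J. reine angew. Math. **488** (1997), 141–188.

[Ro] D. E. Rohrlich, *On $L$-functions of elliptic curves and cyclotomic towers*, Invent. Math. **75** (1984), 409–423.

[Sch] E. F. Schaefer, *Computing a Selmer group of a Jacobian using functions on the curve*, Math. Ann. **310** (1998), 447–471.

[Z] D. Zywina, *Rank one elliptic curves and rank stability*, preprint, 2025.
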